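\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\def\Pb{\mathbb{P}}
\def\Eb{\mathbb{E}}
\def\Zb{\mathbb{Z}}
\def\Gb{\mathbb{G}}
\def\Pbar{\overline{\mathbb{P}}}
\def\Ebar{\overline{\mathbb{E}}}
\def\Tc{\mathcal{T}}
\def\Bc{\mathcal{B}}
\def\Rc{\mathcal{R}}
\def\Kc{\mathcal{K}}
\def\d{\mathrm{d}}
\def\ind{\mathbf{1}}
\def\tb{\mathbf{t}}
\newcommand{\pa}[1]{\overleftarrow{#1}}
\newtheorem{dfn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cly}[lem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\title{Limit laws for transient random walks in random environment on Galton-Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of the Kesten-Kozlov-Spitzer theorem for the transient random walk on a supercritical Galton-Watson tree with bounded i.i.d.\ biases. The tree may or may not have leaves, and the offspring law need only have a finite mean. One exponent $\kappa$ governs the walk. For $\kappa<2$ the hitting times have stable limits, which are replaced by infinitely divisible limits along subsequences when the biases lie on a lattice. At $\kappa=1$ the distance travelled is asymptotic in probability to a multiple of $n/\log n$, and for $\kappa\geq2$ the fluctuations are Gaussian.
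\end{abstract}

{\let\thefootnote\relax\footnotetext{\textit{MSC subject classifications:} Primary 60K37, 60F05; secondary 60E07, 60J80, 60K05.}}

\section{Introduction}
This paper concerns the distance travelled by a transient random walk in random environment on a Galton-Watson tree. On $\Zb$ the corresponding question was answered by Kesten, Kozlov and Spitzer \cite{kks}: a single exponent decides between stable and Gaussian limits and fixes the normalisation. On trees the answer has been incomplete. When there are no leaves, A\"{\i}d\'ekon \cite{ai08} identified the exponent but, to our knowledge, no limit law is known in the range where traps dominate. When there are leaves, non-Gaussian limit laws are known only strictly inside the sub-ballistic regime. We obtain limit laws in all of these cases by one argument.

The model is as follows. Let $\xi$ be an offspring variable with generating function $f(s)=\sum_kp_ks^k$ and mean $m\in(1,\infty)$. Let $q$ be the extinction probability, so that $f'(q)<1$. Let $\Tc$ be the corresponding Galton-Watson tree with root $\rho$. Write $|x|$ for the generation of $x$, $\pa{x}$ for its parent, $c(x)$ for its set of children and $\Tc_x$ for the subtree rooted at $x$. We add a parent $\pa{\rho}$ to the root. The vertices $x\neq\rho$ of $\Tc$ carry independent copies $A_x$ of a variable $A$ with values in $[a^{-1},a]$, for some $a>1$. Given this environment $\omega$, the walk $(X_n)_{n\geq0}$ starts at $\rho$, always steps from $\pa{\rho}$ to $\rho$, and otherwise moves according to
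\[
P^\omega(x,\pa{x})=\frac{1}{1+\sum_{z\in c(x)}A_z},\qquad P^\omega(x,y)=\frac{A_y}{1+\sum_{z\in c(x)}A_z}\quad\text{for }y\in c(x).
\]
A constant $A$ gives the usual biased random walk. We write $\Pb$ for the annealed law, $\Pb^*$ for $\Pb$ conditioned on $\Tc$ being infinite, and $\Delta_n=\inf\{j:|X_j|=n\}$. Throughout we assume that
\begin{equation}\label{trans}
m\min_{0\leq s\leq1}\Eb[A^s]>1.
\end{equation}
By a theorem of Lyons and Pemantle \cite{lp}, the walk is then transient for almost every environment in which $\Tc$ is infinite.

The exponent is defined through the convex function $\psi(s)=f'(q)\Eb[A^s]$, which satisfies $\psi(0)<1$. Set
\begin{equation}\label{kappa}
\alpha=\sup\{s\geq0:\psi(s)\leq1\},\qquad
\theta=\begin{cases}\sup\{s\geq0:\psi(-s)\leq1\}&p_0=0,\\0&p_0>0,\end{cases}\qquad
\kappa=\alpha+\theta.
\end{equation}
We assume that $\kappa<\infty$. Thus $\psi(\alpha)=1$ and, when $p_0=0$, we have $f'(q)=p_1>0$ and $\psi(-\theta)=1$.

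To interpret (\ref{kappa}), regard the product of the weights from $\rho$ to $x$ as the conductance of the edge above $x$. If $p_0>0$, a trap is a finite subtree in which the conductance rises by a large factor $t$, and this has probability of order $t^{-\alpha}$. If $p_0=0$, the walk can leave any subtree by moving forwards. A trap is then an unbranched path along which the conductance rises by a factor $t$ and falls back again. The fall costs an additional factor $t^{-\theta}$.

For $p_0=0$, it is proved in \cite{ai08} that the speed is positive if $\kappa>1$, and that it vanishes if $\kappa<1$, in which case $|X_n|=n^{\kappa+o(1)}$. For $p_0>0$ and constant $A$, the speed is positive exactly when $\kappa>1$ \cite{lpp}. When $\kappa<1$ and $\xi$ has finite variance, Ben Arous, Fribergh, Gantert and Hammond \cite{bfgh} showed that $\Delta_n/n^{1/\kappa}$ has infinitely divisible limits along geometric subsequences. Bowditch \cite{bo} extended this to offspring laws attracted to a stable law of index in $(1,2)$. Hammond \cite{ha}, building on \cite{bh}, obtained a stable limit when $p_0>0$, $\kappa<1$, and $A$ is non-lattice and bounded below by a constant greater than one. For constant $A$, Gaussian fluctuations were established in \cite{pz} for trees without leaves, and in \cite{bo2} for trees with leaves when $\kappa>2$. See \cite{bf} for a survey.

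Our results go beyond these in three ways. For $p_0=0$ they give the limit laws for every $\kappa\leq2$, and they show that the speed is zero at $\kappa=1$. For $p_0>0$ they cover the range $1\leq\kappa\leq2$, for constant as well as random weights. For $p_0>0$ and $\kappa<1$ they allow weights below one and any offspring law with finite mean. In particular, the biased walk at its critical bias $A=1/f'(q)$ moves at rate $n/\log n$. This rate was predicted for percolation clusters by Dhar and Stauffer \cite{ds}, and proved for a percolation model on a ladder in \cite{lm}.

Our argument resembles the decomposition used in \cite{bo}, following \cite{bfgh}. There, the time spent in a deep trap is written as a heavy-tailed number of excursions from its deepest leaf multiplied by a typical excursion length, and $\Delta_n$ is reduced to a sum of independent terms. A trap in a tree without leaves has no such distinguished leaf. We use a similar factorisation at every edge, and remove the resulting overcounting with a telescoping sum.

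\section{Statement of main theorems and proof outline}\label{stmnt}
As in \cite{bfgh,bo,ha}, the form of the limit depends on an arithmetic property of the weights. Let $\Gb$ be the closed multiplicative subgroup of $(0,\infty)$ generated by the support of $A$. It is non-trivial because $\kappa<\infty$.

\begin{dfn}
The environment is \emph{non-lattice} if $\Gb=(0,\infty)$. Otherwise it is \emph{lattice}, and $\Gb=\{b^j:j\in\Zb\}$ for some $b>1$.
\end{dfn}

Call $n\geq1$ a regeneration time if $X_n$ is a previously unvisited child of $X_{n-1}$ and $X_{n-1}$ is never visited again. Let $\Pbar$ be $\Pb$ conditioned on the walk never visiting $\pa{\rho}$. Under $\Pbar$, let $\tau$ be the first regeneration time and $\ell=|X_\tau|$. We shall see that $\ell$ has an exponential moment and that $|X_n|/n\to v:=\Ebar[\ell]/\Ebar[\tau]$ almost surely under $\Pb^*$. The central estimate is the following.

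\begin{thm}\label{tailthm}
If $\kappa>2$ then $\Ebar[\tau^2]<\infty$. If $\kappa\leq2$ then there are $c,C\in(0,\infty)$ such that
\[ct^{-\kappa}\leq\Pbar(\tau>t)\leq Ct^{-\kappa}\qquad\text{for all }t\geq1,\]
and there is a measure $\Pi$ on $(0,\infty)$ such that, as $t\to\infty$ through $\Gb$,
\[t^\kappa\,\Pbar(\tau>xt)\to\Pi((x,\infty))\]
at every continuity point $x>0$ of the right-hand side. In the non-lattice case $\Pi((x,\infty))$ is a positive multiple of $x^{-\kappa}$.
\end{thm}

Define the centring constants by $c_n=0$ if $\kappa<1$, by $c_n=\Ebar[\tau\wedge n]/\Ebar[\ell]$ if $\kappa=1$, and by $c_n=1/v$ if $\kappa>1$. All of the limits in the next three theorems are under $\Pb^*$.

\begin{thm}\label{stabthm}
In the non-lattice case with $\kappa<2$,
\[\frac{\Delta_n-nc_n}{n^{1/\kappa}}\to R\]
in distribution, where $R$ has a non-degenerate, totally asymmetric stable law of index $\kappa$. Moreover, in distribution,
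\[\frac{|X_n|}{n^\kappa}\to R^{-\kappa}\quad\text{if }\kappa<1,\qquad\qquad\frac{|X_n|-vn}{n^{1/\kappa}}\to-v^{1+1/\kappa}R\quad\text{if }1<\kappa<2.\]
\end{thm}

\begin{thm}\label{latthm}
In the lattice case with $\kappa<2$, fix $u>0$ and let $n\to\infty$ along the sequence $\lfloor ub^{\kappa j}\rfloor$. Then
\[\frac{\Delta_n-nc_n}{n^{1/\kappa}}\to R_u\]
in distribution, where $R_u$ has the non-degenerate infinitely divisible law given in (\ref{char}). The full sequence on the left is tight. If $\kappa<1$ then $\Delta_n/n^{1/\kappa}$ and $|X_n|/n^\kappa$ are tight on $(0,\infty)$ as $n\to\infty$. If $1<\kappa<2$ then $(|X_n|-vn)/n^{1/\kappa}$ is tight.
\end{thm}

The remaining results need no subsequences, whether or not the environment is lattice.

\begin{thm}\label{critthm}
\begin{enumerate}
\item If $\kappa=1$ then $v=0$, and $|X_n|\log(n)/n$ converges in probability to a constant in $(0,\infty)$.
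\item If $\kappa=2$ then $(|X_n|-vn)/\sqrt{n\log n}$ converges in distribution to a non-degenerate centred Gaussian law.
\item If $\kappa>2$ then the same holds for $(|X_n|-vn)/\sqrt{n}$.
\end{enumerate}
\end{thm}

An edge is crossed many times only if the walk struggles both to escape below it and to escape above it. These two events depend on disjoint parts of the environment, and they contribute the exponents $\theta$ and $\alpha$ respectively. Section \ref{esc} deals with the first, using a version of Goldie's implicit renewal argument \cite{go}. Section \ref{cross} describes the crossing numbers as a multi-type branching process. This representation goes back to \cite{kks} and was used for recurrent walks on trees in \cite{ar}. Section \ref{regen} shows that few vertices are visited between regenerations. Section \ref{num} finds the density of edges crossed $k$ times by looking backwards from a typical edge, in the spirit of \cite{ai14}. Section \ref{exc} shows that the time spent below such an edge is $k$ times a variable with a limiting law. Section \ref{tail} combines these facts to prove Theorem \ref{tailthm}; related telescoping sums appear in \cite{jo,mw}. Section \ref{conv} deduces the limit theorems.

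We write $c,C$ for positive finite constants that may change from line to line. They never depend on $k$, $n$ or $t$.

\section{Probability of escape}\label{esc}
In this section we determine how often the probability of escaping through a subtree is small. We begin with a renewal lemma that will be used twice.

Say that a sequence $g$ belongs to $\Rc(\nu)$ if $g(k)\sim k^{-\nu}\varpi(k)$, where $\varpi$ is continuous and positive on $(0,\infty)$ and $\varpi(uy)=\varpi(y)$ for all $u\in\Gb$. Such a $\varpi$ is bounded away from $0$ and $\infty$ and is uniformly continuous as a function of $\log y$. Hence, for $g\in\Rc(\nu)$,
\begin{equation}\label{ratio}
g(j)/g(k)\to u^{-\nu}\qquad\text{whenever }k\to\infty\text{ and }j/k\to u\in\Gb.
\end{equation}

We use the key renewal theorem on the whole line \cite[XI.9]{fe} in the following form. Let $S_n$ be a random walk with bounded steps of mean $\lambda>0$, and let $z$ be continuous with $|z(x)|\leq Ce^{-c|x|}$. Then $\sum_{n\geq0}\Eb[z(x-S_n)]-\bar z(x)\to0$ as $x\to\infty$. Here $\bar z=\lambda^{-1}\int z$ if the steps are non-arithmetic, and $\bar z(x)=d\lambda^{-1}\sum_{n\in\Zb}z(x+nd)$ if they are arithmetic with span $d$.

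\begin{lem}\label{ren}
Let $M$ be $A$ or $1/A$, and let $p\in(0,1)$ and $\nu>0$ satisfy $p\Eb[M^\nu]=1$. Let $\chi(r)$ be identically $1$ or equal to $1-1/r$, and define
\[\Kc g(r)=p\,\Eb[\chi(1+Mr)g(1+Mr)].\]
Suppose that $\mu\neq0$ and $\mu'$ are finite measures on $[1,\infty)$ with $\mu=\mu'+\mu\Kc$.
\begin{enumerate}
\item If $\mu'$ has a finite moment of order $s\in(0,\nu)$ then so does $\mu$.
\item If $\mu'$ has a finite moment of order greater than $\nu$ then, for $j\in\{0,1\}$, the sequence $\int r^{-j}(1-1/r)^{k-1}\mu(\d r)$ belongs to $\Rc(\nu+j)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\Kc1\leq p<1$, we have $\mu=\sum_{n\geq0}\mu'\Kc^n$, and in particular $\mu'\neq0$. Let $M_i$ be independent copies of $M$, and set $r_0=r$ and $r_i=1+M_ir_{i-1}$. Then
\[\Kc^ng(r)=p^n\,\Eb\Big[g(r_n)\prod_{i=1}^n\chi(r_i)\Big].\]
The variable $r_n/r$ is at most a sum of $n+1$ products of distinct $M_i$. Therefore
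\[p^n\Eb[r_n^s]\leq r^s(n+1)^{s+1}\max\{p,p\Eb[M^s]\}^n.\]
By convexity $p\Eb[M^s]<1$ for $s\in(0,\nu)$, and the first statement follows.

For the second, choose $\delta\in(0,1)$ such that $\mu'$ has a moment of order $\nu+\delta$. Put $g(y)=y^{-j}e^{-1/y}$ and $I_j(t)=\int g(r/t)\mu(\d r)$. Both $g(y)$ and $|yg'(y)|$ are at most $C\min\{1,y^{\nu+\delta}\}$. So for $r\geq1$,
\[\big|\chi(1+Mr)g((1+Mr)/t)-g(Mr/t)\big|\leq Cr^{-1}\min\{1,(r/t)^{\nu+\delta}\}.\]
By the first statement, $\int r^{\nu+\delta-1}\mu(\d r)<\infty$. The equation for $\mu$ now gives
\[I_j(t)=p\,\Eb[I_j(t/M)]+\epsilon(t),\]
where $\epsilon$ is continuous and $|\epsilon(t)|\leq C\min\{1,t^{-\nu-\delta}\}$.

Let $\widehat\Eb$ denote expectation when the law of each $M_i$ is weighted by $pM_i^\nu$. Under this law $S_n=\log(M_1\cdots M_n)$ has positive drift, again by convexity. Put $U(x)=e^{\nu x}I_j(e^x)$ and $z(x)=e^{\nu x}\epsilon(e^x)$, so that $U(x)=z(x)+\widehat\Eb[U(x-S_1)]$. As $I_j$ is bounded, $\widehat\Eb[U(x-S_n)]\leq Ce^{\nu x}p^n\to0$. Hence $U(x)=\sum_n\widehat\Eb[z(x-S_n)]$. The key renewal theorem gives $t^\nu I_j(t)-\varpi_j(t)\to0$, where $\varpi_j$ is continuous and $\Gb$-invariant.

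We check that $\varpi_j$ is positive. The case $j=0$ gives $\mu((t,\infty))\leq Ct^{-\nu}$. For $t\geq1$ let $T$ be the first $n$ with $M_1\cdots M_n>t$. Since $r_i\geq1+M_1\cdots M_i$,
\[\mu((t,\infty))\geq\int\widehat\Eb\Big[e^{-\nu S_T}\prod_{i=1}^T\chi(r_i)\Big]\mu'(\d r)\geq\mu'([1,\infty))\,(at)^{-\nu}\,\widehat\Eb\Big[\prod_{i\geq1}\chi(1+e^{S_i})\Big].\]
The last expectation is positive because $S_i$ grows linearly. Thus $\mu((t,Ct])\geq ct^{-\nu}$ for a suitable $C$, and so $I_j(t)\geq ct^{-\nu}$.

Finally, $\int r^{-j}e^{-k/r}\mu(\d r)=k^{-j}I_j(k)$ and $|(1-1/r)^{k-1}-e^{-k/r}|\leq Ck^{-1}e^{-k/(2r)}$. The sequence in the statement therefore equals $k^{-j}I_j(k)+O(k^{-\nu-j-1})$.
\end{proof}

Let $\beta_x$ be the quenched probability that the walk started at $x$ never visits $\pa{x}$, and let $\beta=\beta_\rho$. By (\ref{trans}), $\Pb(\beta=0)=q$. Conditioning on the first step gives
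\begin{equation}\label{betarec}
\beta=\frac{S}{1+S},\qquad S=\sum_{i=1}^\xi A_i\beta_i,
\end{equation}
where the $\beta_i$ are independent copies of $\beta$, independent of $\xi$ and the $A_i$. Define
\[\varphi(k)=\Eb[(1-\beta)^k]\quad(k\geq0),\qquad h(k)=\Eb[\beta(1-\beta)^{k-1}]\quad(k\geq1).\]

\begin{lem}\label{beta}
There is $\delta>0$ such that $\Pb(0<\beta\leq\varepsilon)\leq C\varepsilon^\delta$ for all $\varepsilon>0$. If $p_0=0$ then $\varphi\in\Rc(\theta)$ and $h\in\Rc(1+\theta)$. If $p_0>0$ then $\varphi(k)\to q>0$, and $h(k)\leq Ck^{-1-s}$ for each $s\in(0,\delta)$.
\end{lem}
\begin{proof}
Let $G(\varepsilon)=\Pb(0<\beta\leq\varepsilon)$. If $0<\beta\leq\varepsilon\leq1/2$, then by (\ref{betarec}) all the $\beta_i$ are at most $2a\varepsilon$ and not all of them vanish. Hence $G(\varepsilon)\leq f(q+G(2a\varepsilon))-f(q)$. Since $G(0+)=0$ and $f'(q)<1$, there is $\lambda<1$ with $G(\varepsilon)\leq\lambda G(2a\varepsilon)$ for all small $\varepsilon$. Iterating gives the first claim. The claims for $p_0>0$ follow, because $\beta(1-\beta)^{k-1}\leq Ck^{-1-s}\beta^{-s}$ when $\beta>0$.

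Suppose that $p_0=0$. Let $\mu$ be the law of $1/\beta$, and let $\mu'$ be the part of this law coming from $\{\xi\geq2\}$. On $\{\xi=1\}$ we have $1/\beta=1+1/(A_1\beta_1)$. So $\mu=\mu'+\mu\Kc$ with $M=1/A$, $p=p_1$, $\nu=\theta$ and $\chi=1$. On $\{\xi\geq2\}$ we have $1/\beta\leq1+a(\beta_1\beta_2)^{-1/2}$. Thus a moment of order $s$ for $\mu$ gives a moment of order $2s$ for $\mu'$. We start from the small moment provided by the first claim and apply Lemma \ref{ren}(1) repeatedly. This shows that $\mu$ has all moments of order less than $\theta$, and so $\mu'$ has a moment of order greater than $\theta$. Lemma \ref{ren}(2) completes the proof.
\end{proof}

A \emph{type} is a pair $(k,\sigma)$ with $k\geq1$ and $\sigma\in\{0,1\}$. It is \emph{regular} if $\sigma=0$ or $p_0=0$. Let $\theta_1=\theta$ if $p_0=0$. If $p_0>0$, fix $\theta_1\in(0,\delta)$ with $\psi(-\theta_1)<1$. Put
\[\pi(k,0)=\varphi(k),\qquad\pi(k,1)=h(k),\qquad w(k,0)=k^{-\theta},\qquad w(k,1)=k^{-1-\theta_1}.\]
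Lemma \ref{beta} gives
\begin{equation}\label{piw}
0<\pi\leq Cw\quad\text{for all types},\qquad\pi\geq cw\quad\text{for regular types}.
\end{equation}

\section{Crossing numbers form a branching process}\label{cross}
An excursion is a piece of the trajectory which starts at $\rho$ and runs until the next visit to $\pa{\rho}$. Let $E_{k,0}$ be the event that the first $k$ excursions are finite. Let $E_{k,1}$ be the event that the first $k-1$ are finite and the $k$th is infinite. Then $\Pb(E_{k,\sigma})=\pi(k,\sigma)$. An infinite excursion almost surely visits each vertex finitely often, and so it escapes along a ray.

On $E_{k,\sigma}$ we consider only the first $k$ excursions. Set $N_\rho=k$, and for $x\neq\rho$ let $N_x$ be the number of steps from $\pa{x}$ to $x$. Let $\sigma_x=1$ if $x$ lies on the ray of escape and $\sigma_x=0$ otherwise. The visited vertices of $\Tc$, marked with their types $(N_x,\sigma_x)$, form a marked tree. Let $Q_{k,\sigma}$ be its law restricted to $E_{k,\sigma}$, which is a measure of mass $\pi(k,\sigma)$, and let $P_{k,\sigma}=Q_{k,\sigma}/\pi(k,\sigma)$. We write $Q_{k,\sigma}[\cdot]$ and $P_{k,\sigma}[\cdot]$ for integrals. By convention $Q_{0,0}$ is the unit mass on the empty tree.

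Let $\Gamma_k$ be a Gamma$(k,1)$ variable, independent of $\xi$ and the weights $A_i$. Given all of these, let $N_1,\dots,N_\xi$ be independent Poisson variables with means $A_i\Gamma_k$.

\begin{lem}\label{branch}
Let $H\geq0$ be a function of the marked subtrees $\tb_1,\dots,\tb_\xi$ at the children of the root. Then
\begin{align*}
Q_{k,0}[H]&=\Eb\Big[\int H\prod_{i=1}^\xi Q_{N_i,0}(\d\tb_i)\Big],\\
Q_{k,1}[H]&=\Eb\Big[\sum_{i=1}^\xi A_i\int H\;Q_{N_i+1,1}(\d\tb_i)\prod_{j\neq i}Q_{N_j,0}(\d\tb_j)\Big].
\end{align*}
In particular, $P_{k,\sigma}$ is the law of a multi-type Galton-Watson tree.
\end{lem}
\begin{proof}
Give $\rho$ independent Poisson clocks, of rate $1$ for its parent and of rate $A_i$ for its $i$th child. Each step from $\rho$ follows the next clock to ring. Give each child its own sequence of excursions, to be used in order. Under $\Pb$ these sequences are independent of each other and of $\xi$, the $A_i$ and the clocks. Each is distributed as the sequence of excursions from $\rho$.

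Let $\Gamma_k$ be the $k$th ring of the parent's clock, and let $N_i$ be the number of earlier rings of clock $i$. The event $E_{k,0}$ occurs exactly when, for each $i$, the first $N_i$ excursions of child $i$ are finite. This gives the first formula.

The event $E_{k,1}$ occurs exactly when some ring of a child's clock, preceded by exactly $k-1$ rings of the parent's clock, starts an infinite excursion while all earlier rings start finite ones. There is at most one such ring. We sum over its possible times $\gamma$ using the Mecke formula for Poisson processes. Clock $i$ contributes $A_i\,\d\gamma$. The parent's clock contributes $e^{-\gamma}\gamma^{k-1}/(k-1)!$, which is the density of $\Gamma_k$. This gives the second formula.
\end{proof}

The next lemma describes the offspring of a vertex that is crossed many times. Define
\[D=\begin{cases}q^{\xi-1}&p_0>0,\\A_1^{-\theta}\ind_{\{\xi=1\}}&p_0=0.\end{cases}\]
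This variable is not constant, and it has mean one because $f(q)=q$ and $\psi(-\theta)=1$ in the respective cases. Let $\Pb^\infty$ be the law of the weighted Galton-Watson tree in which the law of each family $(\xi;A_1,\dots,A_\xi)$ is weighted by $D$.

\begin{lem}\label{large}
Couple the variables $N_i$ for different $k$ by using the same clocks. As $k\to\infty$,
\[D_k:=\frac{1}{\varphi(k)}\prod_{i=1}^\xi\varphi(N_i)\to D\qquad\text{in }L^1.\]
Moreover, fix $n$ and let $k\to\infty$ through regular types. Then the first $n$ generations under $P_{k,\sigma}$, with marks $N_x/k$, converge in law to the first $n$ generations under $\Pb^\infty$, with marks $\prod_{\rho<y\leq x}A_y$.
\end{lem}
\begin{proof}
Almost surely $N_i/k\to A_i\in\Gb$. By Lemma \ref{beta} and (\ref{ratio}), $D_k\to D$ almost surely; when $p_0=0$ and $\xi\geq2$ we use that $\varphi(k)\to0$. All of these variables have mean one, so Scheff\'e's lemma gives convergence in $L^1$. When $p_0=0$ the same argument applies to
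\[\frac{1}{h(k)}\sum_{i=1}^\xi A_ih(N_i+1)\prod_{j\neq i}\varphi(N_j).\]
By Lemma \ref{branch} these are the densities of the offspring laws, which proves the case $n=1$. Children of regular types are regular, and their crossing numbers tend to infinity in probability. The general case follows by induction.
\end{proof}

\section{Regenerations are close together}\label{regen}
The vertices other than $\rho$ of type $(1,1)$ are exactly those reached at regeneration times. Let the \emph{block} $\Bc$ be what remains of the marked tree after removing these vertices and their descendants. For $\sigma=0$ it is the whole marked tree. We show that blocks have few vertices, even though the walk may spend a long time in them.

\begin{prp}\label{size}
For all types and all $n$, we have $Q_{k,\sigma}(|\Bc|>n)\leq Ce^{-cn}$. Consequently
\begin{equation}\label{logsize}
Q_{k,\sigma}[|\Bc|]\leq Cw(k,\sigma)\log(k+1).
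\end{equation}
\end{prp}
\begin{proof}
We first treat a single finite excursion. Consider the branching process in which an individual with mark $k$ has children with marks $N_1,\dots,N_\xi$, those with mark $0$ being discarded. By Lemma \ref{branch}, $Q_{k,0}$ is the law of this process restricted to extinction. Each $D_k$ has mean one and is not constant, so $\Eb[D_k^{1/2}]<1$. By Lemma \ref{large}, $\Eb[D_k^{1/2}]\to\Eb[D^{1/2}]<1$. Hence $\lambda:=\sup_k\Eb[D_k^{1/2}]<1$.

Start the process from mark $1$ and reveal the offspring of one individual at a time. After $n$ steps, let $\Xi_n\leq1$ be the product of $\varphi(N_x)$ over the individuals that have been born but not yet treated. This is the conditional probability of extinction. Let $F_n$ be the event that such an individual exists. On $F_n$, the next step multiplies $\Xi_n$ by an independent copy of $D_k$, where $k$ is the mark being treated. Therefore
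\[Q_{1,0}(|\Bc|>n)=\Eb[\Xi_n\ind_{F_n}]\leq\Eb[\Xi_n^{1/2}\ind_{F_n}]\leq\lambda^n.\]
Since $Q_{1,0}$ has mass $\varphi(1)<1$, we can choose $c>0$ with $Q_{1,0}[e^{c|\Bc|}]<1$.

Now run the walk under $\Pb$. Whenever no trial is in progress and the walk steps to a new vertex $x\in\Tc\setminus\{\rho\}$, start a trial, which lasts until the walk returns to $\pa{x}$. The environment in $\Tc_x$ is independent of the past, so each trial is conditionally distributed as the first excursion from $\rho$. Let $J$ be the number of vertices of $\Tc$ visited before the first infinite trial, or during the whole walk if there is none. Then
\[\Eb[e^{c(J-1)}]\leq\sum_{n\geq0}Q_{1,0}[e^{c|\Bc|}]^n<\infty.\]
An infinite trial starts at a regeneration time, and it cannot start during a finite excursion. So $|\Bc|\leq J$ on each event $E_{k,\sigma}$, which proves the first claim. For (\ref{logsize}), sum the bound $\min\{Cw(k,\sigma),Ce^{-cn}\}$ over $n$.
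\end{proof}

The marked tree has law $P_{1,1}$ under $\Pbar$. Under $\Pb^*$, the marked tree of the whole walk has the mixture law $\sum_kh(k)P_{k,1}/(1-q)$. By Lemma \ref{branch} and Proposition \ref{size}, the regenerations cut it into an almost surely finite initial block, followed by independent copies of $\Bc$ under $\Pbar$.

Under $\Pbar$ the number of ray vertices in $\Bc$ is $\ell$, so $\ell\leq|\Bc|$ has an exponential moment. For $x\in\Bc$ write
\[Y_x=\sum_{y\in\Bc\cap\Tc_x}N_y,\qquad Y=Y_\rho.\]
The edge above $x\in\Bc\setminus\{\rho\}$ is traversed $2N_x-\sigma_x$ times, and one more step leads to the next block. Hence
\begin{equation}\label{tauY}
\tau=2Y-\ell,\qquad Y\leq\tau\leq2Y.
\end{equation}

\section{Number of heavily crossed edges}\label{num}
Let $\Lambda(k,\sigma)$ be the expected number of vertices of type $(k,\sigma)$ in $\Bc$ under $\Pbar$. The following proposition splits it into a factor $\pi(k,\sigma)$, which comes from the environment below the vertex, and a factor which comes from the environment above it.

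\begin{prp}\label{dens}
For $\sigma\in\{0,1\}$, the sequence $\Lambda(k,\sigma)/\pi(k,\sigma)$ belongs to $\Rc(\alpha+1-\sigma)$.
\end{prp}
\begin{proof}
Kill the walk at $\pa{\rho}$, so that only the first excursion is considered. Let $\eta_x$ be the quenched probability that it visits $x$. Let $1/r_x$ be the quenched probability that the killed walk started at $\pa{x}$ never visits $x$. Thus $\eta_\rho=r_\rho=1$. Neither quantity depends on the environment below $x$. The Markov property shows that $x$ has type $(k,\sigma)$ with quenched probability
\begin{equation}\label{geom}
\eta_x\,r_x^{\sigma-1}(1-1/r_x)^{k-1}\cdot\beta_x^\sigma(1-\beta_x)^{k-\sigma}.
\end{equation}

For $y\in c(x)$ put $S_y=\sum_{z\in c(x)\setminus\{y\}}A_z\beta_z$. From $x$, the probability of stepping to $y$, and the probability of stepping elsewhere and never returning, are in the ratio $A_y$ to $1/r_x+S_y$. Therefore
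\[r_y=1+\frac{A_y}{1/r_x+S_y},\qquad\eta_y=\eta_x(1-1/r_y).\]
Accordingly, define a kernel on the compact space $[1,\infty]$ by
\[\widetilde\Kc g(r)=\Eb\Big[\sum_{i=1}^\xi(1-1/r_i)g(r_i)\Big],\qquad r_i=1+\frac{A_i}{1/r+S_i},\qquad S_i=\sum_{j\neq i}A_j\beta_j.\]
It preserves continuity because $m<\infty$. For $z\in(0,1)$, the measure $\mu_z=(1-z)\Eb[\sum_xz^{|x|}\eta_x\delta_{r_x}]$ satisfies $\mu_z=(1-z)\delta_1+z\mu_z\widetilde\Kc$.

We let $z\uparrow1$. For any set $I$ of types, separating the events $E_{1,0}$ and $E_{1,1}$ and summing over blocks gives
\begin{align}
(1-z)\Eb\Big[\sum_xz^{|x|}\ind_{\{(N_x,\sigma_x)\in I\}}\Big]
&=O(1-z)+\frac{h(1)(1-z)}{1-\Ebar[z^\ell]}\,\Ebar\Big[\sum_{x\in\Bc}z^{|x|}\ind_{\{(N_x,\sigma_x)\in I\}}\Big]\notag\\
&\to\frac{h(1)}{\Ebar[\ell]}\sum_{(k,\sigma)\in I}\Lambda(k,\sigma).\label{abel}
\end{align}
Here we used Proposition \ref{size}. Taking $I$ to be the set of all types shows that the mass of $\mu_z$ has a positive finite limit. So, along a subsequence, $\mu_z$ converges weakly to a finite measure $\mu\neq0$ with $\mu=\mu\widetilde\Kc$. Taking $I=\{(k,\sigma)\}$ and using (\ref{geom}),
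\begin{equation}\label{Lam}
\frac{\Lambda(k,\sigma)}{\pi(k,\sigma)}=\frac{\Ebar[\ell]}{h(1)}\int r^{\sigma-1}(1-1/r)^{k-1}\mu(\d r).
\end{equation}

We have $\Eb[\sum_i\ind_{\{S_i=0\}}]=f'(q)$, and $r_i=\infty$ only if $r=\infty$ and $S_i=0$. Hence $\mu(\{\infty\})=f'(q)\mu(\{\infty\})$, so $\mu$ is carried by $[1,\infty)$. The terms of $\widetilde\Kc$ with $S_i=0$ form the kernel $\Kc$ of Lemma \ref{ren}, with $M=A$, $p=f'(q)$, $\nu=\alpha$ and $\chi(r)=1-1/r$. Thus $\mu=\mu'+\mu\Kc$, where $\mu'$ comes from the terms with $S_i>0$.

By Lemma \ref{beta}, for small $\varepsilon$,
\[\Eb\Big[\sum_i\ind_{\{0<S_i\leq\varepsilon\}}\Big]\leq f'\big(q+\Pb(0<\beta\leq a\varepsilon)\big)-f'(q)\leq C\varepsilon^\delta.\]
So $\Eb[\sum_iS_i^{-\delta/2}\ind_{\{S_i>0\}}]<\infty$. Since $r_i\leq1+a\min\{r,1/S_i\}$, a moment of order $s\geq0$ for $\mu$ gives a moment of order $s+\delta/2$ for $\mu'$. We start from $s=0$ and apply Lemma \ref{ren}(1) repeatedly. This shows that $\mu$ has all moments of order less than $\alpha$, and so $\mu'$ has a moment of order greater than $\alpha$. Now apply Lemma \ref{ren}(2) to (\ref{Lam}).
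\end{proof}

Together with Lemma \ref{beta}, this gives
\begin{equation}\label{Lamw}
\Lambda(\cdot,\sigma)\in\Rc(1+\kappa)\ \text{ for regular types},\qquad
\frac{\Lambda(k,\sigma)}{\pi(k,\sigma)}w(k,\sigma)\leq Ck^{-1-\kappa-\sigma(\theta_1-\theta)}\ \text{ for all types}.
\end{equation}

\section{Excursion times below an edge}\label{exc}
We now show that $Y$ is of order $k$ when the root has type $(k,\sigma)$. From here on, sums over children include only children in $\Bc$. If $U$ is a function of a block, we write $U(y)$ for its value on $\Bc\cap\Tc_y$. The first lemma controls a single generation.

\begin{lem}\label{step}
Let $U_1,\dots,U_l$ be non-negative functions of a block. Suppose that $Q_{j,\sigma}[U_i]\leq w(j,\sigma)j^{s_i}$ for all types, where $s_i\geq0$. Then, with $C$ depending only on the model, $l$ and the $s_i$,
\[Q_{k,\sigma}\Big[\sum_{y_1,\dots,y_l\in c(\rho)\ \mathrm{distinct}}\ \prod_{i=1}^lU_i(y_i)\Big]\leq Cw(k,\sigma)k^{s_1+\dots+s_l}.\]
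\end{lem}
\begin{proof}
For $\gamma>0$ let $N$ be Poisson with random mean $A\gamma$. Put
\begin{gather*}
\Phi(\gamma)=\Eb[\varphi(N)],\qquad H(\gamma)=\Eb[Ah(N+1)],\\
d_i(\gamma)=\Eb\big[Q_{N,0}[U_i]\ind_{\{N\geq1\}}\big],\qquad e_i(\gamma)=\Eb\big[AQ_{N+1,1}[U_i]\big].
\end{gather*}
Given $\Gamma_k$ and $\xi$, the pairs $(A_i,N_i)$ are i.i.d. By Lemma \ref{branch}, the left-hand side is therefore at most
\begin{align}
&\Eb\Big[f^{(l)}(\Phi)\prod_id_i\Big]&&\text{if }\sigma=0,\label{one0}\\
&\Eb\Big[f^{(l)}(\Phi)\sum_ie_i\prod_{j\neq i}d_j+f^{(l+1)}(\Phi)H\prod_id_i\Big]&&\text{if }\sigma=1,\label{one1}
\end{align}
where all functions are evaluated at $\Gamma_k$. The two terms in (\ref{one1}) correspond to the child on the ray being, or not being, one of the $y_i$.

Suppose that $\gamma<1$. Then $1-\Phi(\gamma)\geq c\gamma$, and since $m<\infty$ this gives $f^{(n)}(\Phi(\gamma))\leq C\gamma^{1-n}$ for each $n\geq1$. Also $d_i\leq C\gamma$ and $e_i,H\leq C$. Both integrands are thus bounded, and $\{\Gamma_k<1\}$ contributes at most $C/k!$.

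Suppose that $\gamma\geq1$. Then $\Phi(\gamma)\leq\Phi(1)<1$, so the derivatives of $f$ are bounded. For each real $u$, concentration of the Poisson and Gamma laws gives, as $\gamma\to\infty$ and $k\to\infty$,
\begin{equation}\label{pois}
\Eb[N^u;N\geq1]\sim\Eb[A^u]\gamma^u,\qquad\Eb[A(N+1)^{u-1}]\sim\Eb[A^u]\gamma^{u-1},\qquad\Eb[\Gamma_k^u;\Gamma_k\geq1]\sim k^u.
\end{equation}
Hence $d_i\leq C\gamma^{s_i-\theta}$, $e_i\leq C\gamma^{s_i-1-\theta_1}$ and $H\leq C\gamma^{-1-\theta_1}$. Substituting into (\ref{one0}) and (\ref{one1}) proves the lemma.
\end{proof}

For $s>0$ define $V_s(k,\sigma)=k^sw(k,\sigma)/\pi(k,\sigma)$, and write $V_s(x)$ for its value at the type of $x$. By (\ref{piw}), $V_s(x)\geq cN_x^s$.

\begin{lem}\label{lyap}
For each $s\in(0,\kappa)$ there is $\lambda<1$ such that, for all types and all $n\geq0$,
\[Q_{k,\sigma}\Big[\sum_{x\in\Bc,\,|x|\geq n}V_s(x)\Big]\leq Cw(k,\sigma)\big(\lambda^nk^s+\log(k+1)\big).\]
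\end{lem}
\begin{proof}
Let $V(k,\sigma)=K^\sigma V_s(k,\sigma)$, where $K\geq1$ will be chosen below. We use (\ref{one0}) and (\ref{one1}) with $l=1$ and $U_1=V(\rho)$. Since $\Phi(\gamma)\to q$ as $\gamma\to\infty$, (\ref{pois}) gives
\begin{align*}
Q_{k,0}\Big[\sum_{y\in c(\rho)}V(y)\Big]&\leq\big(\psi(s-\theta)+o(1)\big)\,w(k,0)k^s,\\
Q_{k,1}\Big[\sum_{y\in c(\rho)}V(y)\Big]&\leq\big(K\psi(s-\theta_1)+C+o(1)\big)\,w(k,1)k^s,
\end{align*}
where $C$ does not depend on $K$. By convexity, $\psi(s-\theta)<1$ and $\psi(s-\theta_1)<1$. Choose $K$ large and divide by $\pi(k,\sigma)$. We obtain $\lambda<1$ such that
\[P_{k,\sigma}\Big[\sum_{y\in c(\rho)}V(y)\Big]\leq\lambda V(k,\sigma)+C\]
for all types; the constant $C$ accounts for the finitely many small $k$.

Let $v_n$ be the $P_{k,\sigma}$-expectation of the sum of $V$ over generation $n$ of $\Bc$, and let $z_n$ be the expected size of that generation. The branching property gives $v_{n+1}\leq\lambda v_n+Cz_n$. Therefore $\sum_{j\geq n}v_j\leq C(\lambda^nv_0+P_{k,\sigma}[|\Bc|])$. Multiply by $\pi(k,\sigma)$ and use (\ref{logsize}).
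\end{proof}

\begin{cly}\label{mom}
If $0<s<\kappa$ and $s\leq2$ then $Q_{k,\sigma}[Y^s]\leq Cw(k,\sigma)k^s$ for all types.
\end{cly}
\begin{proof}
For $s\leq1$, use $Y^s\leq\sum_{x\in\Bc}N_x^s$ and Lemma \ref{lyap} with $n=0$. For $1<s\leq2$, expand the square of $Y_x=N_x+\sum_{y\in c(x)}Y_y$ and raise it to the power $s/2\leq1$. This gives
\[Y_x^s-\sum_{y\in c(x)}Y_y^s\leq N_x^s+2N_x^{s/2}\sum_{y\in c(x)}Y_y^{s/2}+\sum_{y\neq z\in c(x)}Y_y^{s/2}Y_z^{s/2}.\]
By the case already proved and Lemma \ref{step}, the conditional expectation of the right-hand side given the type of $x$ is at most $CV_s(x)$. The left-hand sides sum to $Y^s$ over the finite tree $\Bc$. Lemma \ref{lyap} now gives the result.
\end{proof}

Under $\Pb^\infty$ let $W=\sum_x\prod_{\rho<y\leq x}A_y$, and let $W_i$ be the same quantity for the subtree at the $i$th child. Then $W=1+\sum_iA_iW_i$. For $0<s<\min\{1,\kappa\}$ we have $\Eb^\infty[\sum_iA_i^s]=\psi(s-\theta)<1$, so $W$ is almost surely finite. This variable plays the role of the mean excursion time in the infinite trap of \cite{bfgh,bo}.

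\begin{cly}\label{Wconv}
As $k\to\infty$ through regular types, the finite sequence $(Y_y/k)_{y\in c(\rho)}$ under $P_{k,\sigma}$ converges in law to $(A_iW_i)_{i\leq\xi}$ under $\Pb^\infty$.
\end{cly}
\begin{proof}
If the sums are restricted to the first $n$ generations then this is Lemma \ref{large}. For $0<s<\min\{1,\kappa\}$, Lemma \ref{lyap} and (\ref{piw}) give
\[P_{k,\sigma}\Big(\sum_{x\in\Bc,\,|x|\geq n}N_x>\varepsilon k\Big)\leq C\varepsilon^{-s}\big(\lambda^n+k^{-s}\log(k+1)\big).\]
Let $k\to\infty$ and then $n\to\infty$.
\end{proof}

\section{Time is spent near heavily crossed edges}\label{tail}
In this section we prove Theorem \ref{tailthm}. The case $\kappa>2$ follows from Corollary \ref{mom} and (\ref{tauY}), so we assume that $\kappa\leq2$.

By a \emph{test function} we mean a smooth function $F$ on $[0,\infty)$ which vanishes near $0$ and is constant near $\infty$. Define
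\[\Theta_x(t)=F(Y_x/t)-\sum_{y\in c(x)}F(Y_y/t).\]
These terms sum to $F(Y/t)$ over $x\in\Bc$, and their absolute values sum to at most $C|\Bc|$. So the branching property gives
\begin{equation}\label{tele}
\Ebar[F(Y/t)]=\sum_{k,\sigma}\Lambda(k,\sigma)P_{k,\sigma}[\Theta_\rho(t)].
\end{equation}
The next lemma will show that only the terms with $k$ of order $t$ matter.

\begin{lem}\label{dom}
Fix $\delta\in(0,\kappa/2)$. For all types and all $t\geq1$,
\[Q_{k,\sigma}[|\Theta_\rho(t)|]\leq Cw(k,\sigma)\min\{1,(k/t)^{\kappa+\delta}\}.\]
\end{lem}
\begin{proof}
We have $|\Theta_\rho(t)|\leq C(1+|c(\rho)\cap\Bc|)$, so the bound $Cw(k,\sigma)$ follows from Lemma \ref{step}.

For the other bound, put $s=\kappa/2\leq1$. We claim that any finite family of numbers $y_i\geq0$ with sum $T$ satisfies
\begin{equation}\label{elem}
\Big|F(T)-\sum_iF(y_i)\Big|\leq C\Big(\sum_{i\neq j}y_i^sy_j^s\Big)\Big(\sum_ly_l^\delta\Big).
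\end{equation}
Let $F$ vanish on $[0,\varepsilon]$. We may assume that $T>\varepsilon$, and then $\sum_ly_l^\delta\geq\varepsilon^\delta$. Let $y_*$ be a largest term. As $F$ is bounded and Lipschitz, the left-hand side is at most
\[|F(T)-F(y_*)|+\sum_{i\neq*}|F(y_i)|\leq C\sum_{i\neq*}y_i^s.\]
For $i\neq*$ we have $y_i\leq T/2$, and so $\sum_{j\neq i}y_j^s\geq(\varepsilon/2)^s$. This proves (\ref{elem}).

Apply (\ref{elem}) to the number $k/t$ together with the numbers $Y_y/t$ for $y\in c(\rho)$. The extra term $F(k/t)$ is at most $C(k/t)^{\kappa+\delta}$ in absolute value. On expanding the right-hand side of (\ref{elem}) we obtain finitely many sums over one, two or three distinct children. Each has total degree $\kappa+\delta$, and each $Y_y$ appears with exponent at most $s+\delta<\kappa\leq2$. Corollary \ref{mom} and Lemma \ref{step} bound the integral of each sum by $Cw(k,\sigma)(k/t)^{\kappa+\delta}$.
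\end{proof}

\begin{prp}\label{smooth}
For each test function $F$, the quantity $t^\kappa\Ebar[F(Y/t)]$ is bounded for $t\geq1$ and converges as $t\to\infty$ through $\Gb$.
\end{prp}
\begin{proof}
By (\ref{tele}),
\[t^\kappa\Ebar[F(Y/t)]=\sum_\sigma\int_0^\infty t^{1+\kappa}\Lambda(\lceil yt\rceil,\sigma)\,P_{\lceil yt\rceil,\sigma}[\Theta_\rho(t)]\,\d y.\]
By (\ref{Lamw}) and Lemma \ref{dom}, the integrand is bounded in absolute value by
\[C\lceil yt\rceil^{-\sigma(\theta_1-\theta)}\min\{y^{\delta-1},y^{-1-\kappa}\}.\]
The minimum is integrable, which proves boundedness. The contribution of the non-regular types tends to $0$, because for them $\sigma=1$ and $\theta_1>\theta$.

For regular types, fix $y>0$ and let $t\to\infty$ through $\Gb$. By (\ref{Lamw}), $t^{1+\kappa}\Lambda(\lceil yt\rceil,\sigma)$ converges. By Corollary \ref{Wconv},
\[P_{\lceil yt\rceil,\sigma}[\Theta_\rho(t)]\to\Eb^\infty\Big[F(yW)-\sum_{i=1}^\xi F(yA_iW_i)\Big].\]
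The uniform integrability needed here holds because $|c(\rho)\cap\Bc|$ has a bounded second moment, by Lemma \ref{step} and (\ref{piw}). Dominated convergence completes the proof.
\end{proof}

The terms in (\ref{tele}) can have either sign, so we need a separate argument to show that the limit does not vanish.

\begin{lem}\label{lower}
For all $t\geq1$, we have $\Pbar(Y>t)\geq ct^{-\kappa}$.
\end{lem}
\begin{proof}
Let $Z_x$ be the number of $y\in\Bc\cap\Tc_x$ with $N_y>t$, and let $Z=Z_\rho$. By (\ref{Lamw}), $\Ebar[Z]\geq ct^{-\kappa}$. By Lemma \ref{lyap}, $Q_{k,\sigma}[Z]\leq Cw(k,\sigma)(k/t)^s$ for each $s\in(0,\kappa)$. Now
\[Z_x^2-\sum_{y\in c(x)}Z_y^2=\ind_{\{N_x>t\}}\Big(1+2\sum_{y\in c(x)}Z_y\Big)+\sum_{y\neq z\in c(x)}Z_yZ_z.\]
Sum this over $x\in\Bc$. We apply Lemma \ref{step} with $s=2\kappa/3$ when $N_x\leq t$, and with $s=\kappa/3$ when $N_x>t$. By (\ref{Lamw}),
\[\Ebar[Z^2]\leq C\sum_{k\leq t}k^{-1-\kappa}(k/t)^{4\kappa/3}+C\sum_{k>t}k^{-1-\kappa}(k/t)^{2\kappa/3}\leq Ct^{-\kappa}.\]
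Hence $\Pbar(Y>t)\geq\Pbar(Z\geq1)\geq\Ebar[Z]^2/\Ebar[Z^2]\geq ct^{-\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tailthm}]
The two bounds follow from (\ref{tauY}), Proposition \ref{smooth} and Lemma \ref{lower}. For a test function $F$,
\[|F(\tau/t)-F(2Y/t)|\leq Ct^{-1}\ell\,\ind_{\{Y\geq ct\}}.\]
Since $\ell$ has all moments, H\"older's inequality shows that the expectation of this is $o(t^{-\kappa})$. So $t^\kappa\Ebar[F(\tau/t)]$ converges through $\Gb$ for every test function $F$. Combined with the upper bound, this shows that the measures $t^\kappa\Pbar(\tau/t\in\cdot)$ converge vaguely on $(0,\infty)$ to a measure $\Pi$, with no loss of mass at infinity. Replacing $t$ by $ut$ gives $\Pi(u\,\cdot)=u^{-\kappa}\Pi(\cdot)$ for $u\in\Gb$. This determines $\Pi$ up to a constant in the non-lattice case, and the constant is positive by the lower bound.
\end{proof}

\section{Convergence and tightness}\label{conv}
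It remains to pass from the tail of $\tau$ to the walk. Under $\Pb^*$, index the blocks by $i\geq0$ and let $\tau_i$ and $\ell_i$ be their durations and gains in level. For $i\geq1$ the pairs $(\tau_i,\ell_i)$ are independent copies of $(\tau,\ell)$. Write $T_j=\sum_{i\leq j}\tau_i$ and $L_j=\sum_{i\leq j}\ell_i$, and let $K_j$ be the largest number of vertices in any of the blocks $0,\dots,j$. By Proposition \ref{size}, $K_j=O(\log j)$ almost surely. The strong law of large numbers then gives $|X_n|/n\to v$.

Let $X_n^*=\max_{j\leq n}|X_j|$. We shall use
\begin{equation}\label{invert}
0\leq X_n^*-|X_n|\leq K_n+1,\qquad\{X_n^*\geq y\}=\{\Delta_{\lceil y\rceil}\leq n\}\quad(y>0).
\end{equation}

\begin{lem}\label{approx}
Let $j_n=\lfloor n/\Ebar[\ell]\rfloor$. Then $(\Delta_n-T_{j_n})/n^{1/\kappa}\to0$ in probability if $\kappa<2$, and $(\Delta_n-T_{j_n})/\sqrt{n\log n}\to0$ in probability if $\kappa=2$.
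\end{lem}
\begin{proof}
If $L_j\geq n$ then $\Delta_n\leq T_j$, and if $L_j+K_j<n$ then $\Delta_n>T_j$. Let $u_n=\lceil n^{1/2}(\log n)^{1/4}\rceil$. By Chebyshev's inequality for $L_j$, with probability tending to one,
\[T_{j_n-u_n}\leq\Delta_n\leq T_{j_n+u_n}.\]
The difference between these bounds is a sum of $2u_n$ copies of $\tau$. If $\kappa>1$ its mean is $O(u_n)$. If $\kappa\leq1$ its moment of order $3\kappa/4$ is $O(u_n)$. In each case it is negligible on the stated scale.
\end{proof}

\begin{proof}[Proof of Theorems \ref{stabthm} and \ref{latthm}]
Suppose that $n\sim ut^\kappa$, where $u>0$ is fixed and $t\to\infty$ through $\Gb$. In the non-lattice case we can take $u=1$ along the full sequence. Put $\zeta=\tau/n^{1/\kappa}$. By Theorem \ref{tailthm}, $n\Pbar(\zeta\in\cdot)$ converges vaguely to $\Pi_u:=u\Pi(u^{1/\kappa}\,\cdot)$, and $n\Pbar(\zeta>x)\leq Cx^{-\kappa}$ for all $x>0$.

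Let $g(x)$ equal $0$, $x\wedge1$ or $x$ according as $\kappa<1$, $\kappa=1$ or $\kappa>1$. The tail bound provides uniform integrability at $0$ and at $\infty$, so for real $\lambda$,
\[n\,\Ebar\big[e^{i\lambda\zeta}-1-i\lambda g(\zeta)\big]\to\int_0^\infty\big(e^{i\lambda x}-1-i\lambda g(x)\big)\Pi_u(\d x).\]
The tail bound also gives $n|\Ebar[e^{i\lambda\zeta}]-1|^2\leq Cn\Ebar[\zeta\wedge1]^2\to0$, because $\kappa<2$. Taking logarithms of characteristic functions, we see that $(T_{j_n}-nc_n)/n^{1/\kappa}$ converges in distribution to a variable $R_u$ with
\begin{equation}\label{char}
\Eb[e^{i\lambda R_u}]=\exp\Big(\frac{1}{\Ebar[\ell]}\int_0^\infty\big(e^{i\lambda x}-1-i\lambda g(x)\big)\Pi_u(\d x)\Big).
\end{equation}
By Lemma \ref{approx} the same holds for $\Delta_n$. The measure $\Pi_u$ has infinite mass. So $R_u$ is non-degenerate, and it is almost surely positive when $\kappa<1$.

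In the non-lattice case $\Pi_1(\d x)=Cx^{-1-\kappa}\d x$, so $R=R_1$ is stable and has a continuous law. Apply (\ref{invert}) with $y=xn^\kappa$ when $\kappa<1$, and with $y=vn+xn^{1/\kappa}$ when $\kappa>1$. The probability $\Pb^*(X_n^*\geq y)$ tends to $\Pb(R\leq x^{-1/\kappa})$ and $\Pb(R\leq-xv^{-1-1/\kappa})$ respectively. This proves Theorem \ref{stabthm}.

In the lattice case, every sequence tending to infinity has a subsequence of the form $n\sim ub^{\kappa j}$ with $u\in[1,b^\kappa]$. This gives the tightness statements for $\Delta_n$. Those for $|X_n|$ follow from (\ref{invert}) with the same choices of $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critthm}]
Suppose that $\kappa\in\{1,2\}$ and fix $b\in\Gb$ with $b>1$. By Theorem \ref{tailthm} and bounded convergence,
\[\int_{b^j}^{b^{j+1}}s^{\kappa-1}\Pbar(\tau>s)\,\d s\to\int_1^bx^{\kappa-1}\Pi((x,\infty))\,\d x\in(0,\infty).\]
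Summing over $j$ shows that $\Ebar[(\tau\wedge t)^\kappa]\sim C_0\log t$ for some $C_0\in(0,\infty)$, as $t\to\infty$ through all real values.

If $\kappa=1$ then $\Ebar[\tau]=\infty$, so $v=0$. Moreover $c_n\sim C_0\log(n)/\Ebar[\ell]$, and we have shown that $\Delta_n/n-c_n$ is tight. Hence $\Delta_n/(n\log n)\to C_0/\Ebar[\ell]$ in probability. By (\ref{invert}), $|X_n|\log(n)/n\to\Ebar[\ell]/C_0$ in probability.

If $\kappa=2$ then $\Ebar[\tau^2;\tau\leq t]\sim C_0\log t$ is slowly varying, so $\tau$ is in the domain of attraction of the normal law \cite[XVII.5]{fe}. More precisely, $(T_j-j\Ebar[\tau])/\sqrt{j\log j}$ converges to a centred Gaussian law with variance $C_0/2$. Lemma \ref{approx}, and (\ref{invert}) with $y=vn+x\sqrt{n\log n}$, give the second statement.

If $\kappa>2$, let $J_n$ be the index of the block occupied at time $n$, so that $J_n/n\to1/\Ebar[\tau]$ almost surely. Since $\Ebar[\tau^2]<\infty$, the difference between $|X_n|-vn$ and $\sum_{i=1}^{J_n}(\ell_i-v\tau_i)$ is $o(\sqrt n)$ in probability. The summands are centred with finite variance, so Anscombe's theorem gives a Gaussian limit. To see that it is non-degenerate, note that $\tau\geq\ell$ with strict inequality with positive probability, so $v<1$. The event $\tau=\ell=1$ has positive probability, and on it $\ell-v\tau\neq0$.
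\end{proof}

\end{document}
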